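\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbK}{\mathbb K}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\card}{Card}
\DeclareMathOperator{\h}{h}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Linear forms in logarithms at several scales]{Linear forms in logarithms at several scales, and digits in two bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an explicit lower bound for linear forms in logarithms in which the
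height of each algebraic number is divided by its own measure of closeness to $1$.
It follows that $3^{m}$ has more than $\log m/(1000\log\log\log m)$ non-zero binary
digits for every large $m$, with a corresponding result for any integer written in
two independent bases. This improves the order of magnitude of Stewart's bound of
1980. For integers with boundedly many non-zero digits, we also replace the product
of the heights by their sum, and we prove Pillai's conjecture when one of the two
powers is a power of such an integer. All the results are effective.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\Lambda=b_{0}\log\alpha_{0}+\cdots+b_{n}\log\alpha_{n}$ be a non-zero linear
form in logarithms of algebraic numbers, with integer coefficients. Baker's theory
gives
\begin{equation}
\label{eq:baker}
\log|\Lambda|>-C\,a_{0}\cdots a_{n}\log B,
\end{equation}
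where $a_{j}$ bounds the height of $\alpha_{j}$ and $B$ bounds the coefficients
(see \cite{Mat,W}). For three logarithms, the kit of Mignotte and Voutier \cite{MV}
makes the constant small enough to solve particular equations completely.

For many other problems, no value of $C$ would be enough, because the obstacle is
the product in \eqref{eq:baker}. Lang and Waldschmidt conjectured that, for rational
$\alpha_{j}$, it can be replaced by a sum \cite[Introduction to Chapters X and XI]{Lang}.
For fixed rational $\alpha_{j}$, Chudnovsky \cite{Ch} has recently brought the
coefficient of $\log B$ to within $1+\varepsilon$ of the conjectured one, by the
method of \cite{OAI}. That result is ineffective and is not uniform in the heights.

A standard test of these bounds is the number, $s_{g}(M)$, of non-zero digits of a
positive integer $M$ in base $g$. Let $g$ and $g'$ be multiplicatively independent.
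Senge and Straus \cite{SS} showed that $s_{g}(M)+s_{g'}(M)$ tends to infinity with
$M$, and Stewart \cite{St} proved that
\begin{equation}
\label{eq:stewart}
s_{g}(M)+s_{g'}(M)>\frac{\log\log M}{\log\log\log M+C}-1 .
\end{equation}
In particular, $s_{2}(3^{m})\gg\log m/\log\log m$. Stewart also treated recurrence
sequences, and Bugeaud and Kaneko \cite{BK} treated $S$-units. To our knowledge the
order of magnitude in \eqref{eq:stewart} has not been improved since. It is still
the one recorded in \cite{Bug,Ste}.

The denominator in \eqref{eq:stewart} comes from applying \eqref{eq:baker} to each
run of zero digits separately, and so losing a factor $\log B$ each time. Here we
put many runs into one linear form and lose this factor only once. The new form
involves ratios of successive truncations of the expansion. These have large
heights, but they are very close to $1$, each at a different scale.

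Closeness to $1$ has been used since the work of Shorey \cite{Sh}. It enters through
a single parameter, called $E$ in \cite{W} and $\rho$ in \cite{MV}, whose size is
limited by the least favourable $\alpha_{j}$. It is therefore of little help once
the form contains $\log 2$. Our main result, Theorem~\ref{thm:main}, has a separate
parameter for each number. Roughly speaking, if $|\log\alpha_{j}|\le\exp(-v_{j})$,
then $a_{j}$ may be replaced by $a_{j}/v_{j}$, whatever the other numbers are.

\subsection{Uses for the main theorem}

We give three applications in Section~\ref{sect:eg}.

\smallskip
\noindent
(1) For all $M$ beyond an effectively computable bound,
\[
s_{g}(M)+s_{g'}(M)>\frac{\log\log M}{1000\,\log\log\log\log M}.
\]
The same improvement holds for $S$-units and for sequences such as the Fibonacci
numbers (Theorem~\ref{thm:digits}).

\smallskip
\noindent
(2) If the integers $A_{1},\dots,A_{n}$ have boundedly many non-zero digits in
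bounded bases, then a non-zero form $\sum b_{i}\log A_{i}$ has absolute value at least
$(BA_{1}\cdots A_{n})^{-C}$ (Theorem~\ref{thm:sum}). Apart from the value of $C$,
this is the bound predicted by Lang and Waldschmidt.

\smallskip
\noindent
(3) For fixed $c\neq0$, Pillai's equation $x^{m}-y^{p}=c$ has only finitely many
solutions in which $x$ has at most $k$ non-zero digits in a given base, and they can
be effectively bounded (Theorem~\ref{thm:pillai}). All of $x$, $y$, $m$ and $p$ are unknowns.

\subsection{Steps of the proof}

The proof of Theorem~\ref{thm:main} has four steps.

\smallskip
\noindent
(1) We attach a variable $x_{j}$ to each $\alpha_{j}$ and give it a weight that
grows with $v_{j}$.

\smallskip
\noindent
(2) We restrict these variables to an extremal subspace containing
$(b_{0},\dots,b_{n})$. On this subspace a zero estimate provides a non-zero
interpolation determinant, with no degenerate case left over.

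\smallskip
\noindent
(3) If $\Lambda$ is very small, then the matrix is close to one of at most half its
rank, so the determinant is small.

\smallskip
\noindent
(4) The determinant has a large integer factor, and Liouville's inequality gives a
contradiction.

\smallskip
Several of the ingredients are borrowed. Interpolation determinants are due to
Laurent \cite{La}. Working with one exponential and a derivation in the additive
variables is Waldschmidt's dual form of the methods of Baker and Hirata-Kohno
(see \cite{W}). The use of an extremal subgroup comes from Philippon and Waldschmidt
\cite{PW}, and step~(4) is in the spirit of Fel'dman's use of binomial polynomials.
Combining approximations of different sizes through a weighted degree goes back to
Roth, and its use in an interpolation determinant was suggested to us by \cite{OAI}.

\subsection{Future work}

Our results fall well short of what is expected. The number $s_{2}(3^{m})$ should
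have order $m$, and we prove nothing new about the Lang--Waldschmidt conjecture for
general integers. When no $\alpha_{j}$ is close to $1$, Theorem~\ref{thm:main} is
weaker than \cite{Mat}, and we have made no attempt to obtain small numerical
constants. If the quantity $L$ in Theorem~\ref{thm:main} could be made to depend only
on the degree, then our argument would give $s_{2}(3^{m})\gg\log m$.

\subsection{Structure of this article}

The main theorem is stated in Section~\ref{sect:result}. Its lemmas are in
Section~\ref{sect:prelims} and are combined in Section~\ref{sect:proof}. In
Section~\ref{sect:how} we show that an element of a finitely generated group cannot
be well approximated at many nearby scales. Section~\ref{sect:eg} contains the
applications.

\section{Results}
\label{sect:result}

\subsection{Conventions}

We write $\h$ for the absolute logarithmic Weil height and $\bbN$ for the
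non-negative integers. Let $\bbK\subset\bbC$ be a number field of degree $D$ and let
$n\ge1$. For $0\le j\le n$, let $\alpha_{j}\in\bbK^{\times}$, let $\lambda_{j}$ be any
logarithm of $\alpha_{j}$, and let $b_{j}\in\bbZ$. We assume that
\[
b_{0}\neq0\qquad\text{and}\qquad
\Lambda=b_{0}\lambda_{0}+\cdots+b_{n}\lambda_{n}\neq0 .
\]
The $\alpha_{j}$ need not be multiplicatively independent, or even distinct.

\subsection{Notation}

$\bullet$ The real numbers $a_{j}$ satisfy
$a_{j}\ge\max\{1,\h(\alpha_{j}),|\lambda_{j}|\}$.

$\bullet$ The real numbers $1=v_{0}\le v_{1}\le\cdots\le v_{n}$ satisfy
$v_{j}\le a_{j}$, and
\[
|\lambda_{j}|\le\exp(-v_{j})\qquad\text{whenever } v_{j}>1 .
\]

$\bullet$ The real number $B\ge3$ satisfies $B\ge|b_{j}|a_{j}/a_{0}$ for $0\le j\le n$.

$\bullet$ We put $N=n+1$ and
\[
\Omega=\prod_{j=1}^{n}\frac{a_{j}}{v_{j}},\qquad
L=\left\lceil1000D\left(N^{2}+\log\Omega\right)\right\rceil,\qquad
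\omega_{j}=L^{25}\,\frac{a_{j}}{v_{j}}\quad(0\le j\le n).
\]

\subsection{Main Theorem}

\begin{thm}
\label{thm:main}
Under these assumptions, $\log|\Lambda|>-U$, where
\[
U=\max\Bigl\{\omega_{0}\omega_{1}\cdots\omega_{n}\log B,\
\max_{1\le J\le n}v_{J}\,\omega_{J}\omega_{J+1}\cdots\omega_{n}\Bigr\}.
\]
\end{thm}

\begin{rem}
Some term like the second one is necessary, since $\Lambda$ could be equal to
$\lambda_{n}$. For the digit problem it is important that $L$ depends only
polynomially on $n$.
\end{rem}

\section{Preliminaries}
\label{sect:prelims}

\subsection{The theorems of Philippon and Liouville}

We use the following case of Philippon's zero estimate.

\begin{thm}[Philippon]
\label{thm:phil}
Let $G=\bbC^{r}\times\bbC^{\times}$, with its group law written additively. Let
$\Sigma$ be a finite subset of $G$ containing the identity, let $b\in\bbC^{r}$ be
non-zero, and let $T_{0},D_{1},\dots,D_{r+1}$ be positive integers. Let $P$ be a
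non-zero polynomial of degree at most $D_{i}$ in the $i$-th coordinate of $G$.
Suppose that $t\mapsto P(x+tb,y)$ vanishes to order greater than $(r+1)T_{0}$ at
$t=0$ whenever $(x,y)$ is a sum of $r+1$ elements of $\Sigma$.

Then there is a subgroup $G'\neq G$ of the form $V'\times\{1\}$ or
$V'\times\bbC^{\times}$, with $V'$ a linear subspace of $\bbC^{r}$, such that
\[
(T_{0}+1)^{\epsilon}\,\card\bigl((\Sigma+G')/G'\bigr)\,(\dim G')!\prod_{i\in\cJ}D_{i}
\le(r+1)!\,D_{1}\cdots D_{r+1}.
\]
Here $\cJ$ is any set of $\dim G'$ coordinates that are algebraically independent on
$G'$, and $\epsilon=0$ if $b\in V'$, while $\epsilon=1$ otherwise.
\end{thm}

\begin{proof}
This is \cite[Th\'eor\`eme~2.1]{Ph} for $G$ embedded in a product of $r+1$ projective
lines. Translations act linearly on each line, so the constants $c_{i}$ there equal $1$.
We have kept only the term of the Hilbert polynomial of $G'$ that corresponds to $\cJ$.
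\end{proof}

For $s\in\bbZ^{N}$, write $\alpha^{s}=\alpha_{0}^{s_{0}}\cdots\alpha_{n}^{s_{n}}$.
Let $F$ be a Laurent polynomial in $Y_{0},\dots,Y_{n}$ with integer coefficients
whose absolute values have sum at most $A$. Suppose that the exponents of $Y_{j}$ lie
in $[-d_{j},d_{j}]$ and that $F(\alpha)\neq0$. Liouville's inequality
\cite[Chapter~3]{W} gives
\begin{equation}
\label{eq:liouville}
\log|F(\alpha)|\ge-D\Bigl(\log A+2\sum_{j}d_{j}\h(\alpha_{j})\Bigr).
\end{equation}

\subsection{The parameters}

Put $b=(b_{0},\dots,b_{n})$ and
\begin{gather*}
K=\lfloor U/L^{2}\rfloor,\qquad Q=L^{2}K,\qquad
\theta_{j}=L^{21}a_{j}/v_{j},\qquad w_{j}=\max\{1,\lfloor v_{j}/L^{3}\rfloor\},\\
K_{j}=\lfloor K/w_{j}\rfloor,\qquad S_{j}=\lfloor K/(L^{11}a_{j})\rfloor,\qquad
R_{j}=K/(L^{5}a_{j}),\\
T_{0}=\lceil\theta_{0}\cdots\theta_{n}\rceil,\qquad T=(N+1)T_{0},\qquad\kappa=K/T .
\end{gather*}
The weights satisfy $1=w_{0}\le\cdots\le w_{n}$ and $v_{j}/(2L^{3})\le w_{j}\le a_{j}$. Also
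\begin{equation}
\label{eq:small}
|\lambda_{j}|\le\exp(-L^{3}w_{j})\qquad\text{if } w_{j}>1 .
\end{equation}

\begin{lem}
\label{lem:param}
For $0\le j\le n$, we have

\noindent{\rm (a)} $K\ge L^{22}a_{j}$ and $1\le S_{j}\le K_{j}$;

\noindent{\rm (b)} $L^{6}K_{j}/S_{j}\le\theta_{j}$ and $S_{j}>\theta_{j+1}\cdots\theta_{n}$;

\noindent{\rm (c)} $2L^{4}\sum_{i}a_{i}R_{i}\le K$ and $|b_{j}|/B\le R_{j}$;

\noindent{\rm (d)} $B^{T}\le e^{K}$, $\kappa\ge\log B$ and $2R_{0}/\kappa\le e^{L}$.
\end{lem}

\begin{proof}
We have $K\ge U/L^{3}$ and $\omega_{j}=L^{4}\theta_{j}$, so
\[
K\ge L\,v_{j}\theta_{j}\cdots\theta_{n}=L^{22}a_{j}\,\theta_{j+1}\cdots\theta_{n}
\qquad\text{and}\qquad K\ge L\,\theta_{0}\cdots\theta_{n}\log B .
\]
Part~(a) follows, and so does $S_{j}\ge K/(2L^{11}a_{j})$. This gives the second
inequality in~(b), as well as
$L^{6}K_{j}/S_{j}\le2L^{17}a_{j}/w_{j}\le4L^{20}a_{j}/v_{j}\le\theta_{j}$.

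In~(c), the first quantity equals $2NK/L$, and $|b_{j}|/B\le a_{0}/a_{j}\le R_{j}$ by~(a).

Lastly, $T\le L\theta_{0}\cdots\theta_{n}$. Hence $T\log B\le K$ and
$2R_{0}/\kappa=2T/(L^{5}a_{0})\le L^{21N}\Omega$. Since $L\ge1000N^{2}$, we have
$21N\log L\le L/2$. Since $\log\Omega\le L/2$ too, part~(d) follows.
\end{proof}

\subsection{Some combinatorial inequalities}

Let $x_{0},\dots,x_{n}$ be the coordinates on $\bbC^{N}$. For a linear subspace $V$,
let $I(V)$ be the set of $j$ such that some vector of $V$ has its first non-zero
coordinate in position $j$. The $x_{j}$ with $j\in I(V)$ are coordinates on $V$. On
$V$, any other $x_{j}$ is a linear combination of the $x_{i}$ with $i\in I(V)$ and
$i<j$. If $V'\subset V$, then $I(V')\subset I(V)$.

Give $x_{j}$ the weight $w_{j}$, and write $\|k\|=\sum w_{j}k_{j}$. Let $\cP_{d}$ be
the space of restrictions to $V$ of polynomials of weighted degree at most $d$.
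Because the weights are non-decreasing, the monomials $x^{k}$ with $k\in\bbN^{I(V)}$
and $\|k\|\le d$ form a basis of $\cP_{d}$.

\begin{lem}
\label{lem:dim}
Suppose that $0\in I(V)$. Let $Z_{0}$ be a linear form in the variables of weight
$1$, let $K'=K+\lfloor K/L\rfloor$, and let $\cF=\sum_{q=0}^{Q}Z_{0}^{q}\,\cP_{K'}$. Then
\[
\dim\cF\le\tfrac12L^{4}\dim\cP_{K}.
\]
\end{lem}

\begin{proof}
Write $P(d)=\dim\cP_{d}$. For $q\ge1$ we have
$Z_{0}^{q}\cP_{K'-1}\subset Z_{0}^{q-1}\cP_{K'}$, so
\[
\dim\cF\le P(K')+Q\bigl(P(K')-P(K'-1)\bigr).
\]
Let $r=\dim V$, and let $\Pi$ be the product of the $w_{j}$ with $j\in I(V)$. By
Lemma~\ref{lem:param}(a), $\sum w_{j}\le K/L$. Comparing lattice points with volumes,
we obtain
\[
P(K)\ge\frac{K^{r}}{r!\,\Pi},\qquad
P(K')\le\frac{K^{r}(1+2/L)^{r}}{r!\,\Pi}\le2P(K).
\]
As $w_{0}=1$, the difference $P(K')-P(K'-1)$ is the number of
$k\in\bbN^{I(V)\setminus\{0\}}$ with $\|k\|\le K'$. It is therefore at most
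$2K^{r-1}/((r-1)!\,\Pi)\le2rP(K)/K$. Hence $\dim\cF\le(2+2NL^{2})P(K)$, which is enough.
\end{proof}

Let $\cS=\{s\in\bbZ^{N}:0\le s_{j}<S_{j}\text{ for all }j\}$. For a subspace $V$, put
\begin{gather*}
\Sigma_{V}=(\cS-\cS)\cap V,\qquad
\cN(V)=\frac{\card\{(s,s')\in\cS^{2}:s-s'\in V\}}{\card\cS},\\
\phi(V)=\cN(V)\prod_{j\in I(V)}\frac{1}{L^{6}K_{j}} .
\end{gather*}

\begin{lem}
\label{lem:count}
{\rm (a)} We have $\phi(V)\le1$ for every $V$, and $\phi(\bbC^{N})\ge1/T_{0}$.

\noindent
{\rm (b)} If $V'\subset V$, then $\Sigma_{V}$ meets at least $\cN(V)/\cN(V')$ cosets of $V'$.
\end{lem}

\begin{proof}
(a) If $s-s'\in V$, then $s'$ is determined by $s$ and the $s'_{j}$ with $j\in I(V)$.
So $\cN(V)\le\prod_{j\in I(V)}S_{j}$, with equality for $V=\bbC^{N}$. Now use
Lemma~\ref{lem:param}(a) and~(b).

(b) Let $n_{c}$ be the number of points of $\cS$ in the coset $c$ of $V'$. By the
Cauchy--Schwarz inequality, the number of pairs with $s-s'$ in a given coset $c'$ is
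\[
\sum_{c}n_{c}\,n_{c-c'}\le\sum_{c}n_{c}^{2}=\cN(V')\card\cS .
\]
There are $\cN(V)\card\cS$ pairs with $s-s'\in V$, and the result follows.
\end{proof}

\subsection{Degeneracies}

The function $\phi$ takes finitely many values. From now on, $V$ is a subspace of
$\bbC^{N}$ with $\phi(V)$ maximal among those that contain $b$. We put $I=I(V)$ and
$r=\dim V$. Note that $0\in I$, since $b_{0}\neq0$.

\begin{lem}
\label{lem:span}
The space $V$ is spanned by $\Sigma_{V}$.
\end{lem}

\begin{proof}
Let $V_{0}$ be the span of $\Sigma_{V}$, so that $\cN(V_{0})=\cN(V)$. Suppose that
$V_{0}\neq V$ and choose $J\in I\setminus I(V_{0})$. Let $\pi$ be the projection onto
the coordinates with index less than $J$, and let $E$ be its kernel. Let $\cN'$ be
the number of pairs in $\pi(\cS)^{2}$ with difference in $\pi(V_{0})$, divided by
$\card\pi(\cS)$. Then
\[
\cN(V+E)\ge\cN(V_{0}+E)=\cN'\prod_{j\ge J}S_{j}.
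\]
On the other hand, if $s-s'\in V_{0}$, then $s'$ is determined by $s$, $\pi(s')$ and
the $s'_{j}$ with $j\in I(V_{0})$ and $j\ge J$. So
\[
\cN(V)=\cN(V_{0})\le\cN'\prod_{j\ge J,\ j\in I(V_{0})}S_{j}.
\]
Now $I(V+E)=I\cup\{J,\dots,n\}$, and $J$ lies in $I$ but not in $I(V_{0})$. By
Lemma~\ref{lem:param}(b),
\[
\frac{\phi(V+E)}{\phi(V)}\ge S_{J}\prod_{j>J,\ j\notin I}\frac{S_{j}}{L^{6}K_{j}}
\ge\frac{S_{J}}{\theta_{J+1}\cdots\theta_{n}}>1 .
\]
This contradicts the choice of $V$.
\end{proof}

\subsection{A zero lemma}
\label{subsect:zero}

For the rest of this section we assume that $\alpha^{b}=e^{\Lambda}$ is not a root of
unity. By Lemma~\ref{lem:span}, a non-zero multiple of $b$ is an integer combination
of elements of $\Sigma_{V}$. So there is $\sigma\in\Sigma_{V}$ such that
$\alpha^{\sigma}$ is not a root of unity. Put
\[
\Sigma=\Sigma_{V}\cup\{\sigma,2\sigma,\dots,L^{5}\sigma\},
\]
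and let $\Sigma^{*}\subset V$ be the set of sums of $r+1$ elements of $\Sigma$. Every
$s\in\Sigma^{*}$ satisfies $|s_{j}|\le(N+1)L^{5}S_{j}\le R_{j}$.

Write $[t^{\tau}]$ for the coefficient of $t^{\tau}$. We consider the matrix with entries
\begin{equation}
\label{eq:entry}
\alpha^{\ell s}\;[t^{\tau}]\prod_{j\in I}(s_{j}+tb_{j})^{k_{j}}.
\end{equation}
Its rows are indexed by $(s,\tau)$ with $s\in\Sigma^{*}$ and $0\le\tau\le T$. Its
columns are indexed by $(k,\ell)$ with $k\in\bbN^{I}$, $\|k\|\le K$ and
$0\le\ell<L^{4}$. There are $m=L^{4}\dim\cP_{K}$ columns. Since
$m\le L^{4}(K+1)^{N}$ and $K\ge L^{22}$, we have
\begin{equation}
\label{eq:m}
4m\le e^{K}.
\end{equation}

\begin{prop}
\label{prop:zero}
This matrix has rank $m$.
\end{prop}

\begin{proof}
A linear relation between the columns gives a non-zero polynomial $P$ on
$G=V\times\bbC^{\times}$, of degree at most $K_{j}$ in $x_{j}$ for $j\in I$ and at
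most $L^{4}$ in the last coordinate. For each $s\in\Sigma^{*}$, the function
$P(s+tb,\alpha^{s})$ vanishes to order greater than $T\ge(r+1)T_{0}$ at $t=0$.

We apply Theorem~\ref{thm:phil} to the image, $\widetilde\Sigma$, of $\Sigma$ under
the homomorphism $s\mapsto(s,\alpha^{s})$. We take for $\cJ$ the set $I(V')$,
together with the last coordinate if $G'=V'\times\bbC^{\times}$. With
$\delta=r-\dim V'$, we have $(r+1)!/(\dim G')!<L^{\delta+1}$, so
\begin{equation}
\label{eq:obstruction}
(T_{0}+1)^{\epsilon}\card\bigl((\widetilde\Sigma+G')/G'\bigr)
<L^{\delta+5}\prod_{j\in I\setminus I(V')}K_{j}.
\end{equation}

If $\delta=0$, then $G'=V\times\{1\}$. The multiples of $\sigma$ give more than
$L^{5}$ classes, contrary to \eqref{eq:obstruction}.

If $\delta\ge1$, then $L^{\delta+5}\le L^{6\delta}$. So \eqref{eq:obstruction} and
Lemma~\ref{lem:count}(b) give
\[
(T_{0}+1)^{\epsilon}\phi(V)<\phi(V').
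\]
If $b\in V'$, this contradicts the choice of $V$. If $b\notin V'$, then $\epsilon=1$
and $\phi(V)\ge\phi(\bbC^{N})\ge1/T_{0}$. So $\phi(V')>1$, contrary to
Lemma~\ref{lem:count}(a).
\end{proof}

We fix $m$ rows that give a non-zero determinant, $\Delta$. We put
\[
W_{k}=\prod_{j\in I}(2R_{j})^{k_{j}}\qquad\text{and}\qquad W=\prod_{(k,\ell)}W_{k},
\]
where the second product is over all the columns. Let $\cD$ be the polydisc
$|x_{j}|\le2R_{j}$ in $\bbC^{N}$. By Lemma~\ref{lem:param}(c), $s+tb\in\cD$ for
$s\in\Sigma^{*}$ and $|t|\le1/B$. Cauchy's inequality and Lemma~\ref{lem:param}(d) give
\begin{equation}
\label{eq:coeff}
\Bigl|[t^{\tau}]\prod_{j\in I}(s_{j}+tb_{j})^{k_{j}}\Bigr|\le B^{T}W_{k}\le e^{K}W_{k}.
\end{equation}

\subsection{An upper bound for $|\Delta|$}

\begin{prop}
\label{prop:upper}
If $|\Lambda|\le e^{-Q}$, then $\log|\Delta|\le\log W+m(6K-Q/2)$.
\end{prop}

\begin{proof}
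Write $\sum_{j}\lambda_{j}x_{j}=Z_{0}+Z_{1}$, where $Z_{0}$ contains the variables of
weight $1$ and $Z_{1}$ contains the others. Fix $\ell<L^{4}$. By
Lemma~\ref{lem:param}(c), we have $\ell\sum|\lambda_{j}x_{j}|\le K$ on $\cD$.

Let $F_{0}=\sum_{q\le Q}(\ell Z_{0})^{q}/q!$. On $\cD$,
\[
|e^{\ell Z_{0}}-F_{0}|\le\sum_{q>Q}\frac{K^{q}}{q!}
\le e^{-Q}\sum_{q\ge0}\frac{(eK)^{q}}{q!}\le e^{3K-Q}.
\]

Let $F_{1}$ be the sum of the terms of weighted degree at most $K/L$ in the Taylor
series of $e^{\ell Z_{1}}$. Take $x\in\cD$ and replace each $x_{j}$ by
$\zeta^{w_{j}}x_{j}$, with $|\zeta|=\exp(L^{3})$. By \eqref{eq:small}, the value of
$|\ell Z_{1}|$ at the new point is at most $2L^{4}\sum R_{j}\le K$. By Cauchy's
inequality in $\zeta$, the part of $e^{\ell Z_{1}}$ of weighted degree $q$ is at most
$\exp(K-L^{3}q)$ in absolute value on $\cD$. Summing over $q>K/L$, we get
\[
|e^{\ell Z_{1}}-F_{1}|\le2e^{K-Q}.
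\]
Hence $|e^{\ell(Z_{0}+Z_{1})}-F_{0}F_{1}|\le4e^{4K-Q}$ on $\cD$.

At $x=s+tb$, with $s\in\Sigma^{*}$ and $|t|\le1/B$, the function
$e^{\ell(Z_{0}+Z_{1})}$ takes the value $\alpha^{\ell s}e^{\ell t\Lambda}$. This differs
from $\alpha^{\ell s}$ by at most $2L^{4}e^{K}|\Lambda|\le e^{2K-Q}$. So
\[
|\alpha^{\ell s}-(F_{0}F_{1})(s+tb)|\le e^{5K-Q}.
\]
By Cauchy's inequality in $t$, the entry \eqref{eq:entry} differs from
\begin{equation}
\label{eq:approx}
[t^{\tau}]\,(x^{k}F_{0}F_{1})(s+tb)
\end{equation}
by at most $e^{6K-Q}W_{k}$.

The line $s+tb$ lies in $V$. So \eqref{eq:approx} depends only on the restriction of
$x^{k}F_{0}F_{1}$ to $V$, and depends on it linearly. This restriction belongs to the
space $\cF$ of Lemma~\ref{lem:dim}. Therefore the matrix with entries
\eqref{eq:approx} has rank at most $m/2$.

Divide column $(k,\ell)$ by $W_{k}$. By \eqref{eq:coeff}, the entries of the original
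matrix are then at most $e^{2K}$ in absolute value. So $\Delta/W=\det(A'+A'')$, where
$A'$ has rank at most $m/2$ and entries at most $2e^{2K}$, while $A''$ has entries at
most $e^{6K-Q}<1$. Expand by multilinearity in the columns. Each non-zero term takes
at least $m/2$ columns from $A''$, so
\[
|\Delta|/W\le2^{m}\,m!\,(2e^{2K})^{m}\,e^{(6K-Q)m/2}.
\]
The result follows from \eqref{eq:m}.
\end{proof}

\subsection{A lower bound for $|\Delta|$}

Replacing $\alpha$ by variables $Y_{0},\dots,Y_{n}$ in \eqref{eq:entry}, we can write
$\Delta=F(\alpha)$, where $F$ is a non-zero Laurent polynomial with integer
coefficients. Let $C_{F}$ be the greatest common divisor of its coefficients.

\begin{lem}
\label{lem:content}
We have $\log(W/C_{F})\le m(L+9)K$.
\end{lem}

\begin{proof}
For a prime $p$, let $\psi_{k}(z)=(z^{p}-z)^{\lfloor k/p\rfloor}z^{k-p\lfloor k/p\rfloor}$,
which is monic of degree $k$. We make two different changes of basis in $\cP_{K}$,
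applying each one to the columns with a given $\ell$, for every $\ell$.

First, replace $x^{k}$ by $\prod_{j\in I}\psi_{k_{j}}(x_{j})$. This change is
unitriangular over $\bbZ$, so it does not alter $F$. Each polynomial
$(s_{j}+tb_{j})^{p}-(s_{j}+tb_{j})$ lies in the ideal $(p,t)$ of $\bbZ[t]$. So the
new entries in column $(k,\ell)$ have $p$-adic order at least
$\sum_{j}\lfloor k_{j}/p\rfloor-T$. Thus
\begin{equation}
\label{eq:smallp}
\ord_{p}C_{F}\ge\sum_{(k,\ell)}\Bigl(\sum_{j\in I}\lfloor k_{j}/p\rfloor-T\Bigr).
\end{equation}

Second, suppose that $p\nmid b_{0}$, and replace $x^{k}$ by
\[
x_{0}^{k_{0}}\prod_{j\in I\setminus\{0\}}\psi_{k_{j}}\bigl(x_{j}-(b_{j}/b_{0})x_{0}\bigr).
\]
This polynomial has weighted degree at most $K$, because $w_{0}\le w_{j}$. It differs
from $x^{k}$ by monomials of smaller total degree in the variables other than
$x_{0}$. So this change is unitriangular over the local ring $\bbZ_{(p)}$. Along the
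line $s+tb$, each form $x_{j}-(b_{j}/b_{0})x_{0}$ is constant, with value in
$\bbZ_{(p)}$. Thus
\begin{equation}
\label{eq:largep}
\ord_{p}C_{F}\ge\sum_{(k,\ell)}\ \sum_{j\in I\setminus\{0\}}\lfloor k_{j}/p\rfloor
\qquad(p\nmid b_{0}).
\end{equation}

We use \eqref{eq:smallp} for $p\le\kappa$, and \eqref{eq:largep} for the primes
$p>\kappa$ that do not divide $b_{0}$. For $z\ge1$, the estimates of Chebyshev and
Mertens give $\sum_{p\le z}\log p\le2z$ and $\sum_{p\le z}(\log p)/p\ge\log z-2$. Hence
\begin{equation}
\label{eq:mertens}
\sum_{p\le z}\lfloor k/p\rfloor\log p\ge k\log z-2k-2z .
\end{equation}
Apply \eqref{eq:mertens} to $k_{0}$ with $z=\kappa$, and to each other non-zero
$k_{j}$ with $z=k_{j}$. Since $\sum k_{j}\le K$ and $2\kappa\le K$, the error terms
total at most $5K$ in each column. The term $T$ in \eqref{eq:smallp} costs at most
$2T\kappa=2K$. The omitted primes cost at most
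\[
K\sum_{p\mid b_{0},\ p>\kappa}\frac{\log p}{p}\le\frac{K\log B}{\kappa}\le K .
\]
Therefore, with terms having $k_{j}=0$ read as $0$,
\[
\log\frac{W}{C_{F}}\le\sum_{(k,\ell)}\Bigl(k_{0}\log\frac{2R_{0}}{\kappa}
+\sum_{j\in I\setminus\{0\}}k_{j}\log\frac{2R_{j}}{k_{j}}+8K\Bigr).
\]
The first term in the bracket is at most $LK$, by Lemma~\ref{lem:param}(d). The sum
over $j$ is at most $\sum2R_{j}/e\le K$.
\end{proof}

\begin{prop}
\label{prop:lower}
We have $\log|\Delta/C_{F}|\ge-Dm(L+12)K$.
\end{prop}

\begin{proof}
By \eqref{eq:coeff}, \eqref{eq:m} and Lemma~\ref{lem:content}, the absolute values of
the coefficients of $F/C_{F}$ have sum at most
$m!\,e^{mK}W/C_{F}\le\exp(m(L+11)K)$. The exponents of $Y_{j}$ are at most
$mL^{4}R_{j}$ in absolute value. Now apply \eqref{eq:liouville} and
Lemma~\ref{lem:param}(c).
\end{proof}

\section{Proof of Main Result}
\label{sect:proof}

Suppose first that $e^{\Lambda}$ is a root of unity. It lies in $\bbK$, so its order
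is at most $2D^{2}$. As $\Lambda\neq0$, we have $|\Lambda|\ge\pi/D^{2}>e^{-U}$.

Otherwise, Proposition~\ref{prop:zero} provides the non-zero determinant $\Delta$.
Assume that $|\Lambda|\le e^{-U}$. Since $Q\le U$, Proposition~\ref{prop:upper} and
Lemma~\ref{lem:content} give
\[
\log|\Delta/C_{F}|\le m\bigl((L+15)K-L^{2}K/2\bigr).
\]
Comparing this with Proposition~\ref{prop:lower}, we find that
$L^{2}/2\le(D+1)(L+15)\le4DL$. This is impossible, as $L\ge1000D$, and
Theorem~\ref{thm:main} is proved. \qed

\section{How to use Theorem~\ref{thm:main}}
\label{sect:how}

Given successively better approximations to a number, we take their ratios as the
numbers close to $1$. If each approximation has precision much larger than its
height, then each one gains a fixed factor, and together they overcome the single
factor $\log B$.

Let $\bbK$ be a real number field of degree $D$, and let $\Gamma$ be a finitely
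generated group of positive elements of $\bbK$. For $u\in\Gamma$ of large height, put
\[
H=\h(u),\qquad q=\lceil\log\log H\rceil,\qquad\nu=q^{60},\qquad X_{i}=\nu^{3i}.
\]
Call an integer $i\ge1$ \emph{admissible} if $X_{i}\le\sqrt H$. Call an admissible $i$
\emph{exceptional} if there is a positive $\xi\in\bbK$ with
\[
\h(\xi)\le X_{i}\qquad\text{and}\qquad|\log(u/\xi)|\le\exp(-\nu X_{i}).
\]

\begin{prop}
\label{prop:scales}
Suppose that $H$ exceeds an effectively computable bound depending only on $\bbK$ and
$\Gamma$. Then at most $q$ of any $2q$ consecutive admissible integers are
exceptional. Moreover, at least $\log H/(800\log\log\log H)$ admissible integers are
not exceptional.
\end{prop}

\begin{proof}
Fix a basis $\gamma_{1},\dots,\gamma_{r}$ of $\Gamma$ and write
$u=\prod\gamma_{i}^{m_{i}}$. There is a constant $c\ge1$ such that $|m_{i}|\le cH$,
$\h(\gamma_{i})\le c$ and $|\log\gamma_{i}|\le c$ for all $i$.

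Suppose that $q+1$ of some $2q$ consecutive admissible integers are exceptional. Let
$y_{0}<\cdots<y_{q}$ be the corresponding values of $X_{i}$, and let
$\xi_{0},\dots,\xi_{q}$ be the approximations. Then $y_{j}\ge\nu^{3}y_{j-1}$ and
$y_{q}\le\nu^{6q}y_{0}$. Consider
\[
\Lambda=\log\frac{\xi_{q}}{u}
=\log\xi_{0}-\sum_{i=1}^{r}m_{i}\log\gamma_{i}+\sum_{j=1}^{q}\log\frac{\xi_{j}}{\xi_{j-1}} .
\]
This is non-zero because $\h(\xi_{q})\le\sqrt H<\h(u)$, and it satisfies
\begin{equation}
\label{eq:ub}
\log|\Lambda|\le-\nu y_{q}.
\end{equation}

We apply Theorem~\ref{thm:main} with the logarithms in the order displayed. For
$\alpha_{0}=\xi_{0}$ we take $a_{0}=Dy_{0}$. For each $\gamma_{i}$ we take $a=c$ and
$v=1$. Since $|\log(\xi_{j}/\xi_{j-1})|\le2\exp(-\nu y_{j-1})$, for $\xi_{j}/\xi_{j-1}$
we can take
\[
a=2y_{j}\qquad\text{and}\qquad v=\nu y_{j-1}/2 .
\]
We can also take $B=H^{2}$, so that $\log B\le2e^{q}$. We have
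\[
\Omega=c^{r}(4/\nu)^{q}\,y_{q}/y_{0}\le c^{r}\nu^{6q}.
\]
So $L=O(q^{2})$, and $\Theta=L^{25}$ satisfies $4\Theta/\nu\le1/q$ for large $H$.

The products in $U$ telescope. The term that starts at $\xi_{j}/\xi_{j-1}$ is
\[
\frac{\nu y_{j-1}}{2}\prod_{i=j}^{q}\frac{4\Theta y_{i}}{\nu y_{i-1}}
=\frac{\nu y_{q}}{2}\Bigl(\frac{4\Theta}{\nu}\Bigr)^{q-j+1}<\nu y_{q}.
\]
The terms that start at a $\gamma_{i}$ are smaller than the first term of $U$, and that
term is
\[
\Theta Dy_{0}\,(\Theta c)^{r}\Bigl(\frac{4\Theta}{\nu}\Bigr)^{q}\frac{y_{q}}{y_{0}}\log B
\le2Dc^{r}\Theta^{r+1}\Bigl(\frac{e}{q}\Bigr)^{q}y_{q}<y_{q}
\]
for large $H$. Hence $U<\nu y_{q}$, contrary to \eqref{eq:ub}. This proves the first assertion.

There are $\lfloor\log H/(360\log q)\rfloor$ admissible integers. Divide them into
blocks of length $2q$, discarding fewer than $2q$ of them. At least half of each block
is not exceptional. As $q=o(\log H/\log q)$ and $\log q\sim\log\log\log H$, the second
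assertion follows.
\end{proof}

\section{Examples}
\label{sect:eg}

\subsection{Example~1: digits in two bases}

Put $f(x)=\log x/(1000\log\log\log x)$.

\begin{thm}
\label{thm:digits}
Let $g\ge2$ be an integer. Each of the following inequalities holds beyond an
effectively computable bound that depends only on the fixed data.

\noindent
{\rm (a)} Let $g'\ge2$ be an integer multiplicatively independent of $g$. Then
$s_{g}(M)+s_{g'}(M)>f(\log M)$ for all large $M$.

\noindent
{\rm (b)} Let $S$ be a finite set of primes. Then $s_{g}(M)>f(\log M)$ for all large
$M$ that are composed of primes in $S$ and are not divisible by $g$.

\noindent
{\rm (c)} Let $\beta>0$ and $\gamma>1$ be real algebraic numbers, with $\gamma$
multiplicatively independent of $g$. Let $\delta>0$, and let $M_{m}$ be positive integers
with $M_{m}=\beta\gamma^{m}(1+O(e^{-\delta m}))$. Then $s_{g}(M_{m})>f(m)$ for all large $m$.
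\end{thm}

Part~(c) applies to the powers of $3$ in base $2$, and to the Fibonacci numbers in
every base.

\begin{proof}
Write $M=g^{\mu}\sum_{j=0}^{\mu}d_{j}g^{-j}$, where the $d_{j}$ are the digits and
$d_{0}\neq0$. We say that $d_{j}$ has \emph{depth} $j\log g$. Let $\eta(x)$ be the sum
of the terms $d_{j}g^{-j}$ of depth at most $x$. Then $1\le\eta(x)<g$ and
$\h(\eta(x))\le x+\log g$. If no non-zero digit has depth in $(x,x']$, then
\begin{equation}
\label{eq:trunc}
0\le\log\frac{M}{g^{\mu}\eta(x)}\le g\,e^{-x'}.
\end{equation}

(a) Define $\mu'$ and $\eta'(x)$ in the same way for the base $g'$. We apply
Proposition~\ref{prop:scales} to $u=g^{\mu}/g'^{\mu'}$, in the group generated by $g$
and $g'$. By multiplicative independence, $H=\h(u)\asymp\log M$.

Let $i$ be admissible, and suppose that neither expansion has a non-zero digit with
depth in
\begin{equation}
\label{eq:window}
\bigl(X_{i}/\nu,\ \nu^{2}X_{i}\bigr].
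\end{equation}
Put $\xi=\eta'(X_{i}/\nu)/\eta(X_{i}/\nu)$. For large $M$, \eqref{eq:trunc} gives
\[
\h(\xi)\le\frac{2X_{i}}{\nu}+\log(gg')\le X_{i},\qquad
|\log(u/\xi)|\le(g+g')e^{-\nu^{2}X_{i}}\le e^{-\nu X_{i}}.
\]
So $i$ is exceptional. The intervals \eqref{eq:window} are disjoint, so distinct
non-exceptional admissible integers give distinct non-zero digits. Therefore
\[
s_{g}(M)+s_{g'}(M)\ge\frac{\log H}{800\log\log\log H}>f(\log M).
\]

(b) We argue in the same way with $u=M/g^{\mu}$ and $\xi=\eta(X_{i}/\nu)$, in the group
generated by $g$ and $S$. Some prime $p$ divides $g$ to a higher power than it
divides $M$. So the denominator of $u$ is at least $p^{\mu-1}$, and again $H\asymp\log M$.

(c) We take $M=M_{m}$, $u=\beta\gamma^{m}/g^{\mu}$ and $\xi=\eta(X_{i}/\nu)$, in the
group generated by $\beta$, $\gamma$ and $g$. Here $H\asymp m$. The estimate for
$|\log(u/\xi)|$ has an extra term $O(e^{-\delta m})$, which is harmless because
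$\nu X_{i}\le\nu\sqrt H=o(m)$.
\end{proof}

\subsection{Example~2: the sum of the heights}

\begin{lem}
\label{lem:sparse}
Suppose that $A\ge2$ has at most $k$ non-zero digits in base $g$. Then $A$ is the
product of $g^{\mu}$, with $0\le\mu\log g\le\log A$, and at most $k$ positive rational
numbers. Each of these has parameters $a$ and $v$ as in Section~\ref{sect:result} with
\[
a/v\le3\log g\qquad\text{and}\qquad a\le\log A+3\log g .
\]
\end{lem}

\begin{proof}
Write $A=g^{\mu}\sum_{j}d_{j}g^{-\mu_{j}}$, where now the $d_{j}$ are the non-zero
digits and $0=\mu_{0}<\mu_{1}<\cdots$. Let $\eta_{j}$ be the partial sums. Our factors
are $\eta_{0}=d_{0}$ and the ratios $\eta_{j}/\eta_{j-1}$. For $d_{0}$, take
$a=3\log g$ and $v=1$. The ratio $\eta_{j}/\eta_{j-1}$ is a quotient of two integers
less than $g^{\mu_{j}+1}$, and $0<\log(\eta_{j}/\eta_{j-1})\le g^{1-\mu_{j}}$. So we can
take $a=(\mu_{j}+1)\log g$ and $v=\max\{1,(\mu_{j}-1)\log g\}$.
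\end{proof}

\begin{thm}
\label{thm:sum}
For positive integers $n$, $k$ and $g$, there is an effectively computable $C$ with the
following property. Let $A_{1},\dots,A_{n}\ge2$ be integers, each having at most $k$
non-zero digits in some base not exceeding $g$. If $b_{1},\dots,b_{n}$ are integers of
absolute value at most $B$, then $\Lambda=b_{1}\log A_{1}+\cdots+b_{n}\log A_{n}$ is
either zero or satisfies
\[
|\Lambda|>(BA_{1}\cdots A_{n})^{-C}.
\]
\end{thm}

\begin{proof}
Put $A=A_{1}\cdots A_{n}$. Expand each $\log A_{i}$ by Lemma~\ref{lem:sparse} and add
$\log2-\log2$ to the form. We apply Theorem~\ref{thm:main} with $\alpha_{0}=2$,
$b_{0}=1$ and $a_{0}=1$, ordering the other numbers by their values of $v$. The number
of logarithms and all the ratios $a_{j}/v_{j}$ are bounded in terms of $n$, $k$ and $g$.
So all the $\omega_{j}$ are bounded. Each product of a coefficient with its $a_{j}$ is
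$O(B\log A)$, and each $v_{j}$ is $O(\log A)$. Hence $U=O(\log B+\log A)$.
\end{proof}

\subsection{Example~3: $x^{m}-y^{p}=c$}

\begin{thm}
\label{thm:pillai}
Let $c\neq0$, $g\ge2$ and $k\ge1$ be integers. The solutions of $x^{m}-y^{p}=c$ in
integers $x,y,m,p\ge2$ with $s_{g}(x)\le k$ are bounded by an effectively computable
function of $c$, $g$ and $k$.
\end{thm}

\begin{proof}
The implied constants below depend only on $c$, $g$ and $k$. We may assume that
$x^{m}\ge4c^{2}$. Then $\Lambda=p\log y-m\log x$ satisfies $0<|\Lambda|\le x^{-m/2}$,
and so $p\log y\asymp m\log x$.

Expand $\log x$ by Lemma~\ref{lem:sparse}, and apply Theorem~\ref{thm:main} with
$\alpha_{0}=y$, $b_{0}=p$ and $a_{0}=2\log y$. For $j\ge1$ we have $\omega_{j}\ll1$,
$v_{j}\ll\log x$ and $|b_{j}|a_{j}\ll m\log x\ll pa_{0}$. So we can take $B\ll p$, and
we obtain
\[
m\log x\ll\max\{\log y\log p,\ \log x\}.
\]
Hence $p\ll\log p$ or $m\ll1$, so one of the two exponents is bounded.

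Schinzel and Tijdeman \cite{ST} proved that if a polynomial with integer coefficients
and at least two distinct roots takes a value $z^{e}$, with $|z|>1$, at an integer,
then $e$ is effectively bounded. Applied to $X^{m}-c$ or to $X^{p}+c$, this bounds the
other exponent.

Finally, fix $m$ and $p$. If $m=p=2$, we factor $x^{2}-y^{2}$. Otherwise we use Baker's
effective bound \cite{Ba} for the integer solutions of $y^{p}=F(x)$, valid when
$p\ge3$ and $F$ has two simple roots, or when $p=2$ and $F$ has three simple roots.
\end{proof}

\end{document}
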